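\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sK}{\mathcal K}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sS}{\mathcal S}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\CH}{\operatorname{CH}}
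\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eu}{\mathsf e}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\QS}{\mathrm{QS}}
\newcommand{\QE}{\mathrm{QE}}

\begin{document}

\title{Covers of Elliptic Curves Modulo Rational Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\noindent A hidden harmony is stronger than an apparent one.\newline

\noindent -- Heraclitus \hfill\break

\begin{abstract}
We consider the cycles on the moduli space of smooth curves of genus $g$
formed by the degree $d$ covers of a varying elliptic curve. We prove that
their classes in the rational Chow ring are the Fourier coefficients of a
cusp form of weight $2g$. This was known in cohomology and conjectured
modulo rational equivalence. We also prove quasimodularity of the
corresponding $n$-point cycles. The rational equivalences come from torus
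localization on cones over two twisted pencils of elliptic curves.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper is about generating series for covers of elliptic curves whose
coefficients are algebraic cycles modulo rational equivalence. We work over
$\C$, and all Chow groups have rational coefficients. Fix $g\ge2$ and
consider the maps $f:C\to E$ of degree $d$ from a smooth curve of genus $g$
to a smooth curve of genus $1$, both curves being allowed to vary. These
depend on $2g-2$ parameters. Forgetting $E$ and $f$, we obtain the
\emph{$d$-elliptic cycle}
\begin{equation}\label{Zd}
Z_d\in\CH^{g-1}(\sM_g)\,.
\end{equation}
Thus $Z_1=0$, and $Z_2$ is the class of the bielliptic locus.

For a fixed target $E$ the theory is well understood. The numbers of simply
branched covers are the coefficients of quasimodular forms, by Dijkgraaf
\cite{D} and Kaneko and Zagier \cite{KZ}. Bloch and Okounkov \cite{BO} proved
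quasimodularity of the whole character of the infinite wedge representation
and computed its $n$-point functions. This accounts for covers with arbitrary
ramification \cite{EO} and for the stationary Gromov--Witten theory of $E$
\cite{OP}. Oberdieck and Pixton \cite{ObP} lifted quasimodularity to
cohomology classes on $\overline{\sM}_{g,n}$. When the target moves, one
leaves the tautological ring and there is no longer a combinatorial model. For
example, $Z_2$ is not tautological for $g=12$ \cite{vZ}; see also \cite{GP2}.

Lian \cite{Li} conjectured that the closures of the cycles $Z_d$ nevertheless
form a quasimodular form with values in $\CH^{g-1}(\overline{\sM}_g)$, and he
proved this for $g=2,3$. The cycle $Z_d$ is the Torelli pullback of a
Noether--Lefschetz cycle on $\sA_g$ \cite{GL1}. Greer and Lian \cite{GL2} and
Iribar L\'opez \cite{IL} conjectured that these cycles form a modular form of
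weight $2g$ with values in $\CH^{g-1}(\sA_g)$. The image of the latter
conjecture in cohomology was recently proved by Garc\'ia, Greer and Iribar
L\'opez \cite{GGI}, by Yao \cite{Y}, and, as reported in \cite{GGI}, by Cheek,
Tamura and Xia. The closest result to ours is \cite[Theorem D]{GGI}, which says
that the cohomology classes of the $Z_d$ form a cusp form.

Those proofs use the theta forms of Kudla and Millson \cite{KM}, which do not
produce rational equivalences. On orthogonal Shimura varieties rational
equivalences are supplied by Borcherds products \cite{Bor}, and cycles of
higher codimension are reduced to divisors \cite{Zh}, \cite{BR}. For the cycles
\eqref{Zd} no such reduction is known. We construct the rational equivalences
in a different way and prove the restriction to $\sM_g$ of both conjectures.
Write $\Mod_k$ for the space of modular forms of weight $k$ for
$\mathrm{SL}_2(\Z)$ with rational coefficients, and
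$\Delta=q\prod_{j\ge1}(1-q^j)^{24}$.

\begin{thm}\label{thmA}
For every $g\ge2$,
$$
\sum_{d\ge1}Z_d\,q^d\ \in\ \CH^{g-1}(\sM_g)\otimes\Delta^2\,\Mod_{2g-24}\,.
$$
\end{thm}

In particular, the infinitely many classes $Z_d$ span a space of finite
dimension, and those with $d\le g/6$ suffice to span it. All of them are zero
for $g\le11$ and for $g=13$.

Theorem \ref{thmA} is the case $n=1$ of a statement about $n$-point cycles.
For a nonempty subset $J$ of $[n]=\{1,\dots,n\}$ let
$$
S^J_d\in\CH^{g-2+|J|}(\sM_{g,n})
$$
be the cycle of degree $d$ covers for which the marked points $p_i$, $i\in J$,
lie in one fibre of $f$. Put $S^J=\sum_dS^J_dq^d$ and $S^\emptyset=0$. Let
$\psi_i$ be the cotangent line classes, and write
$$
\psi_K=\prod_{i\in K}\psi_i\,,\qquad J^c=[n]\setminus J\,,\qquad
E_2=1-24\sum_{j\ge1}\frac{j\,q^j}{1-q^j}\,.
$$
Our main result is the following.

\begin{thm}\label{thmB}
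For all $g\ge2$ and $n\ge1$, the series
\begin{equation}\label{Shat}
\widehat S:=\sum_{J\subset[n]}\Big(-\frac{E_2}{12}\Big)^{n-|J|}\psi_{J^c}\,S^J
\end{equation}
lies in $\CH^{g+n-2}(\sM_{g,n})\otimes\Delta^2\,\Mod_{2g+2n-26}$. In
particular, $S^{[n]}$ is quasimodular of weight $2g+2n-2$, and
\begin{equation}\label{anomaly}
\frac{\partial}{\partial E_2}\,S^{[n]}=
\frac1{12}\sum_{i=1}^n\psi_i\,S^{[n]\setminus\{i\}}\,.
\end{equation}
\end{thm}

\begin{cor}\label{corC}
Let $\mu_1,\dots,\mu_n\ge0$. The cycles of degree $d$ covers such that
$p_1,\dots,p_n$ lie in one fibre and $df$ vanishes to order at least $\mu_i$ at
$p_i$ are the coefficients of a quasimodular form of weight $2g+2n-2$ with
values in $\CH^*(\sM_{g,n})$.
\end{cor}

When $\sum\mu_i=2g-2$, these cycles are the curves swept out by the
square-tiled surfaces counted in \cite{EO}. Equation \eqref{anomaly} is an
analogue, for a moving target, of the holomorphic anomaly equation of
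\cite{ObP}. For $n\ge2$ we know no reference for Theorem \ref{thmB} even in
cohomology.

Here is the idea of the proof. Embed $E$ as a complete intersection and
consider maps from $C$ to a projective cone over $E$. The cone is Fano, so the
virtual class of the space of maps of large degree pushes forward to zero on
$\sM_{g,n}$. A torus acts on the cone and fixes $E$ and two more points.
Localization turns the vanishing into a linear relation among the cycles
$S^J_d$ and tautological classes. The coefficients are hypergeometric, and the
classical modular parametrization of hypergeometric functions shows that the
relations express modularity.

The use of such a cone is borrowed from the work of Chang, Guo, Li and Li on
the quintic threefold \cite{CGLL}, \cite{CGL}; a related construction is in
\cite{FL}. The summation of rational tails is Givental's \cite{Gi}, and its
outcome has the form of the wall-crossing formula of \cite{CK}. Relations on
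$\sM_g$ have often been found by localization; see for example \cite{PP}.

The difficulty particular to our problem is that $E$ must run through a
complete family, which has singular members, and both these and the vertex of
the cone obstruct the construction of a virtual class. We deal with the vertex
by twisting the cone with a very positive vector bundle on $C$. We deal with
the singular members by twisting with a torsor under the $\ell$-torsion of $E$,
after which they admit no sections at all. The price is that only covers which
are primitive at $\ell$ are seen, and one gets forms of level $\ell^2$. We
therefore run the argument for both $\ell=2$ and $\ell=3$, and comparison of
the two answers brings the level down to $1$.

We do not prove the conjectures of \cite{Li}, \cite{GL2}, \cite{IL} in full.
The extension to $\overline{\sM}_g$ and the statement on $\sA_g$ remain open in
the Chow ring; see Remark \ref{rem:boundary}.

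Sections \ref{sec:cycles} and \ref{sec:quasi} contain preliminaries. The basic
relation, Theorem \ref{thmP}, is stated in section \ref{sec:pencils} and proved
in sections \ref{sec:master}--\ref{sec:base}. The theorems above are deduced
from it in section \ref{sec:concl}, and section \ref{sec:ex} gives examples.

\section{Preliminaries on Hurwitz cycles}\label{sec:cycles}

Let $\sH_d$ be the stack of data $(C,p_1,\dots,p_n;E,o;f)$, where
$(C,p_1,\dots,p_n)$ is a point of $\sM_{g,n}$, $(E,o)$ is an elliptic curve, and
$f:C\to E$ has degree $d\ge1$. It is smooth of dimension $2g-1+n$. There is one
parameter for $(E,o)$, there are $2g-2$ for the branch divisor, and there are
$n$ for the marked points. The forgetful map $\pi:\sH_d\to\sM_{g,n}$ is proper,
because an elliptic quotient of an abelian variety with good reduction has
good reduction (see \cite{GL1}). The precise definition of our cycles is
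\begin{equation}\label{defS}
S^J_d=\pi_*\Big(\prod_{i\in J}f(p_i)^*[o]\cap[\sH_d]\Big)\,.
\end{equation}
The divisors in \eqref{defS} meet properly. For $J=\emptyset$ we get zero,
since $f$ can be translated. The class $S^J_d$ is pulled back from
$\sM_{g,J}$, and $S_d^{\{i\}}$ is the pullback of $Z_d$. Recall that the class
$\lambda=c_1(T^*_oE)$ is zero in $\CH^1(\sM_{1,1})$.

\begin{lem}\label{lem:ram}
The class of the locus in Corollary \ref{corC} is
$\prod_i\mu_i!\,\psi_i^{\mu_i}\cdot S^{[n]}_d$.
\end{lem}

\begin{proof}
Inside the local complete intersection $\{f(p_1)=\dots=f(p_n)=o\}$, which has
dimension $2g-1$, the locus is by definition the zero scheme of the jets of
$df$. These form a section of a bundle with Chern roots $j\psi_i-\lambda$,
$1\le j\le\mu_i$. A cover in the locus has at most $2g-2-\sum\mu_i$ branch
points other than $o$. So the zero scheme has the expected dimension, and its
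cycle is the Euler class.
\end{proof}

\begin{defn}
Let $\ell$ be a prime. A cover $f$ is \emph{$\ell$-primitive} if
$f_*:H_1(C,\Z)\to H_1(E,\Z/\ell)$ is onto. We write $S^J_\ell=S^J_\ell(q)$ for
the part of the series $S^J$ contributed by $\ell$-primitive covers.
\end{defn}

Let $V_\ell$ be the operator $F(q)\mapsto F(q^\ell)$, and put
\begin{equation}\label{defP}
P^{(r)}_\ell=(1-\ell^{\,r-1}V_\ell)(1-\ell^{\,r}V_\ell)\,.
\end{equation}

\begin{lem}\label{lem:isog}
$S^J_\ell=P^{(|J|)}_\ell S^J$.
\end{lem}

\begin{proof}
We may assume $1\in J$ and work on the substack $f(p_1)=o$. The smallest
subgroup of $H_1(E,\Z)$ which has index a power of $\ell$ and contains
$f_*H_1(C,\Z)$ gives a unique factorization $f=\phi\circ f'$. Here
$\phi:E'\to E$ is an isogeny of some degree $\ell^j$, the cover $f'$ is
$\ell$-primitive, and $f'(p_1)=o'$. For given $f'$ and $j$ there are
$1+\ell+\dots+\ell^j$ choices of $\phi$. Since $\lambda=0$, the class $[o]$ is
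symmetric and trivial along the zero section, and so $\phi^*[o]=\ell^j[o']$.
Applying this to the other $|J|-1$ factors in \eqref{defS}, we get
$$
S^J=\sum_{j\ge0}(1+\ell+\dots+\ell^j)\,\ell^{\,j(|J|-1)}\,V_\ell^j\,S^J_\ell\,.
$$
The operator on the right is the inverse of $P^{(|J|)}_\ell$.
\end{proof}

We call a class on $\sM_{g,n}$ \emph{tautological} if it is a polynomial in the
$\psi_i$ and the classes $\kappa_j$ pulled back from $\sM_g$. We shall use two
vanishing theorems in the Chow ring. Tautological classes of codimension at
least $g-1$ vanish on $\sM_g$ \cite{Lo}, and tautological classes of codimension
at least $g$ vanish on $\sM_{g,n}$ \cite{GV}.

\section{Quasimodular forms of two levels}\label{sec:quasi}

Write $q=e^{2\pi i\tau}$ and $\theta=q\frac{d}{dq}$, and let $k>0$ be even. The
ring of quasimodular forms for $\Gamma_0(N)$ is the polynomial ring in $E_2$
over the ring of holomorphic modular forms \cite{KZ}. Let $\QM_k(N)$ be its part
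of weight $k$, with complex coefficients. Let $\QS_k(N)$ be the subspace of
polynomials in $E_2$ whose coefficients are cusp forms.

By \cite{KZ} (see also \cite[\S5.3]{Za}), $\QM_k(N)$ is the direct sum of the line
$\C\,\theta^{k/2-1}E_2$ and the images under $\theta^j$ of the spaces of modular
forms of weight $k-2j>0$. In this decomposition $\QS_k(N)$ is the sum of the
images of the cusp forms. The images of the Eisenstein series, together with
$\theta^{k/2-1}E_2$, span a complement $\QE_k(N)$.

Since $\ell E_2(q^\ell)-E_2(q)$ is a modular Eisenstein series, $V_\ell$ preserves
both summands (raising the level), and
\begin{equation}\label{dV}
\frac{\partial}{\partial E_2}\circ V_\ell=
\frac1\ell\,V_\ell\circ\frac{\partial}{\partial E_2}\,.
\end{equation}

\begin{lem}\label{lem:two}
Let $F\in q\,\C[[q]]$, and let $R_2,R_3$ be polynomials with constant term $1$.
If
$$
F_2=R_2(V_2)F\in\QM_k(4)\quad\text{and}\quad F_3=R_3(V_3)F\in\QS_k(9)\,,
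$$
then $F\in\QS_k(1)$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{comm}
R_3(V_3)F_2=R_2(V_2)F_3\,.
\end{equation}
Hence $R_3(V_3)$ kills the component of $F_2$ in $\QE_k(4)$. Looking at the lowest
positive power of $q$, we see that this component is constant, and therefore
zero.

By the theory of newforms \cite{AL}, the series $V_2^aV_3^b\theta^j\varphi$ are
linearly independent, where $\varphi$ runs over normalized cuspidal newforms of
weight $k-2j$ and $a,b,j\ge0$. Moreover
$$
F_2=\sum_{j,\varphi}A_{j,\varphi}(V_2)\,\theta^j\varphi\,,\qquad
F_3=\sum_{j,\varphi}B_{j,\varphi}(V_3)\,\theta^j\varphi\,,
$$
where the polynomial $A_{j,\varphi}$ (resp.\ $B_{j,\varphi}$) is zero unless the
level of $\varphi$ divides $4$ (resp.\ $9$). Equation \eqref{comm} says that
$$
R_3(Y)A_{j,\varphi}(X)=R_2(X)B_{j,\varphi}(Y)
$$
in $\C[X,Y]$. So only forms of level $1$ occur, and
$A_{j,\varphi}=B_{j,\varphi}(0)R_2$. Thus $F_2=R_2(V_2)F'$ with $F'\in\QS_k(1)$.
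As $R_2(V_2)$ is injective on $q\,\C[[q]]$, we get $F=F'$.
\end{proof}

\section{Two pencils of elliptic curves}\label{sec:pencils}

For $\ell=2,3$ we fix a pencil of curves $X_b\subset\PP^{m-1}$, where
$b=(b_0:b_1)\in B=\PP^1$, and a group $G\cong(\Z/\ell)^2$ in $\mathrm{PGL}_m$
preserving every member.

For $\ell=2$, take $m=4$ and
$$
X_b:\quad x_1^2+x_2^2+x_3^2+x_4^2=0\,,\qquad
b_0(x_1^2-x_2^2)+b_1(x_3^2-x_4^2)=0\,.
$$
The group $G$ consists of the changes of an even number of signs.

For $\ell=3$, take $m=3$ and the Hesse pencil
$$
X_b:\quad b_0(x_1^3+x_2^3+x_3^3)+b_1x_1x_2x_3=0\,.
$$
The group $G$ is generated by the cyclic permutation of the coordinates and by
$\operatorname{diag}(1,\zeta,\zeta^2)$, $\zeta=e^{2\pi i/3}$.

We denote the degrees of the equations by $a_j$, so that $\sum a_j=m$. We also
set
$$
(\nu,\gamma)=(1,16)\ \text{ for }\ell=2\,,\qquad
(\nu,\gamma)=(3,27)\ \text{ for }\ell=3\,.
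$$

Let $B^\circ\subset B$ parametrize the smooth members. On these $G$ acts as the
group of translations of order dividing $\ell$. Put $E_b=X_b/G$. The divisor
$\{x_1=0\}$ (resp.\ $\{x_1x_2x_3=0\}$) on $X_b$ is a single orbit, cut out by a
form of degree $\nu$. We take its image as the origin $o\in E_b$. All singular
members are cycles of rational curves, so the resulting map
$B^\circ\to\sM_{1,1}$ is finite and surjective.

\begin{lem}\label{lem:nosec}
Let $\widetilde C\to C$ be a connected $G$-torsor over a smooth projective
curve. If there is a $G$-equivariant map $\widetilde C\to X_b$, then
$b\in B^\circ$ and the map is not constant.
\end{lem}

\begin{proof}
The image is irreducible and $G$-invariant. So it is enough to check that $G$
fixes no point of any $X_b$ and preserves no component of a singular $X_b$.

For $\ell=3$, the group has no fixed point in $\PP^2$. Dually it preserves no
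line, and the singular members are triangles.

For $\ell=2$, the fixed points are the coordinate points, which do not lie on
the first quadric. For $b_0=0$ the curve $X_b$ consists of two conics in the
planes $x_3=\pm x_4$, which $G$ exchanges; the case $b_1=0$ is the same. For
$b_0=b_1$ it consists of the four lines $x_1=\pm ix_3$, $x_2=\pm ix_4$, each of
which is moved by $\operatorname{diag}(1,1,-1,-1)$; the case $b_0=-b_1$ is the
same. There are no other singular members.
\end{proof}

For $b\in B^\circ$, an equivariant map $\widetilde C\to X_b$ is the same thing as
a map $f:C\to E_b$ with an identification $\widetilde C\cong f^*X_b$. This torsor
is connected exactly when $f$ is $\ell$-primitive.

Define power series $I_0(y)$ and $I_1(y)$ by
\begin{equation}\label{I01}
\sum_{e\ge0}y^e\,\frac{\prod_j\prod_{s=1}^{a_je}(a_jh+sz)}{\prod_{s=1}^e(h+sz)^m}
=I_0+I_1\frac hz+O\Big(\frac{h^2}{z^2}\Big)\,,
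\end{equation}
and set $D=y\frac{d}{dy}$ and $L=I_1/I_0$. Then $I_0$ and $I_0\log y+I_1$ solve
the hypergeometric equation with parameters $(\frac1\ell,1-\frac1\ell;1)$ in the
variable $\gamma y$. Their Wronskian is
\begin{equation}\label{wronsk}
(1+DL)\,I_0^2=\frac1{1-\gamma y}\,.
\end{equation}
Introduce variables $w$ and $q$ by
\begin{equation}\label{mirror}
w=y^{1/\nu}\,,\qquad q=w\,e^{L/\nu}\,.
\end{equation}
The classical inversion formulas of Jacobi (for $\ell=2$) and of Ramanujan and
the Borweins (for $\ell=3$) then read as follows; see \cite[\S5.4]{Za},
\cite{BB}, \cite{BBG}.
\begin{align*}
\ell=2:\quad& I_0=\Big(\sum_{j\in\Z}q^{j^2}\Big)^2, &
w&=\frac{\eta(\tau)^8\eta(4\tau)^{16}}{\eta(2\tau)^{24}}\,;\\
\ell=3:\quad& I_0=\sum_{i,j\in\Z}q^{3(i^2+ij+j^2)}\,, &
w&=\frac{\eta(9\tau)^3}{\eta(3\tau)\,I_0}\,,\quad
1-27w^3=\frac{\eta(3\tau)^9}{\eta(9\tau)^3I_0^3}\,.
\end{align*}
We need only the following consequences.
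\begin{enumerate}
\item[(a)] $I_0$ is a holomorphic modular form of weight $1$ with quadratic
character, and $w$ is a modular function, for $\Gamma_0(\ell^2)$.
\item[(b)] For $\ell=2$, $I_0$ has no zero and $w$ has no pole in the upper
half-plane.
\item[(c)] For $\ell=3$, $w$ vanishes at the cusp $\infty$, and $1-27w^3$ vanishes
at the other cusps.
\end{enumerate}

We can now state the basic relation.

\begin{thm}\label{thmP}
Let $\ell=2$ or $3$. There is a polynomial $\Pi$ with coefficients in
$\CH^{g+n-2}(\sM_{g,n})$ and without constant term such that
\begin{equation}\label{basic}
\sum_{J\subset[n]}(-\theta\log I_0)^{n-|J|}\,\psi_{J^c}\,S^J_\ell
=I_0^{2g+2n-2}\,(1-\gamma w^\nu)^n\,\Pi(w)\,.
\end{equation}
\end{thm}

\section{Beginning of the proof of Theorem \ref{thmP}}\label{sec:master}

Fix $\ell$. Let $T_0$ be the stack of points of $\sM_{g,n}$ together with a
connected $G$-torsor $\widetilde C\to C$. It is proper and \'etale over
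$\sM_{g,n}$. The torsor twists $\PP^{m-1}$ into a projective bundle over $C$, and
our first task is to lift this to a suitable vector bundle.

For $k>0$ let $T_k$ be the stack of points of $T_0$ together with a vector bundle
$W$ of rank $m$ on $C$ and isomorphisms
$$
\PP(W)\cong\widetilde C\times_G\PP^{m-1}\,,\qquad
(\det W)^{\otimes(2g-2)}\cong\omega_C^{\otimes k}\,.
$$
Here $\PP$ denotes the bundle of lines. Over a given point of $T_0$ such data
exist for all $k$ in one residue class mod $m$. Two choices differ by a torsor on
$C$ under the group of $m(2g-2)$-th roots of unity. So $T_k\to T_0$ is proper and
\'etale, and every connected component of $T_0$ is the image of a connected
component $T$ of some $T_k$ with
\begin{equation}\label{pos}
k>m(g-1)\,.
\end{equation}
We fix such a $T$ and write $\sC\to T$ for the universal curve.

On the finite cover $\widetilde C$ the bundle $W$ becomes a sum of $m$ copies of
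one line bundle. Therefore
\begin{equation}\label{cW}
c(W)=(1+v)^m\,,\qquad v=\frac{k}{m(2g-2)}\,c_1(\omega_{\sC/T})\,.
\end{equation}

Consider the projective bundle
$$
\sP=\PP(W\oplus\sO\oplus\sO)\times B\longrightarrow\sC\times B\,,
$$
with homogeneous coordinates $(x,u_1,u_2)$, where $x$ takes values in $W$. The
torus $\TT=(\C^*)^2$ scales $u_1$ and $u_2$. Let $H$ be the equivariant first Chern
class of $\sO(1)$. We name the equivariant parameters $t_1,t_2$ so that the divisor
$\{u_a=0\}$ has class $H+t_a$. The Chern roots of $W\otimes\sO(1)$ are all equal to
$$
h=H+v\,.
$$

The preimage of $G$ in $\mathrm{GL}_m$ acts on each equation of the pencil by a
character. So the equations define sections $F_j(x)$ of line bundles $N_j$ on $\sP$,
and $c_1(N_j)$ is $a_jh$ or $a_jh+\beta$, where $\beta$ is the class of a point of
$B$. Put $N=\bigoplus N_j$, and let
$$
\sY=\{F_j(x)=0\text{ for all }j\}\subset\sP\,.
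$$
This is a flat family of three-dimensional complete intersections over
$\sC\times B$. Its fibres are cones over the curves $X_b$. The fixed locus of $\TT$
in $\sY$ is the disjoint union of the \emph{base}
$$
\sX=\sY\cap\{u_1=u_2=0\}
$$
and two \emph{vertices} $\infty_1,\infty_2$, the coordinate sections in $\{x=0\}$.
Over a point of $T\times B$ the base is $\widetilde C\times_GX_b$.

\begin{defn}
$\sQ_\delta\to T\times B$ is the stack of stable maps $f:C'\to\sY$ to the fibres of
$\sY\to T\times B$ such that $C'$ has genus $g$, the composite $c:C'\to C$ has
degree $1$, and $\deg f^*H=\delta$.
\end{defn}

Thus $C'$ is a copy of $C$, the \emph{main component}, with rational trees
attached. The stack $\sQ_\delta$ is Deligne--Mumford, carries an action of $\TT$,
and is proper over $T$. We write $\rho$ for the projection to $T$. Relative to $B$
and to the smooth stack of all $c:C'\to C$, it has the usual equivariant
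obstruction theory \cite{BF}, dual to
\begin{equation}\label{obs}
R\Gamma\Big(C',\ f^*\big[\,T_{\sP/\sC\times B}\xrightarrow{\ dF\ }N\,\big]\Big)\,,
\end{equation}
where the two terms are in degrees $0$ and $1$. Since the fibres of $\sY$ are
singular, \eqref{obs} might have cohomology in degree $2$. The two twists were
introduced to prevent this.

\begin{lem}\label{lem:perfect}
The complex \eqref{obs} has no cohomology in degree $2$.
\end{lem}

\begin{proof}
By Serre duality we must show that a section $\xi$ of
$\omega_{C'}\otimes f^*N^\vee$ which annihilates the image of $dF$ is zero. The
bundles $f^*N_j$ have nonnegative degree on each component of the rational trees.
Hence $\xi$ vanishes on the trees, by induction starting from the leaves, and it is
a regular section of $\omega_C\otimes f^*N^\vee$ on the main component.

Suppose $x$ does not vanish identically on the main component. Then it defines a
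rational, hence regular, section of $\widetilde C\times_GX_b\to C$. By Lemma
\ref{lem:nosec} the curve $X_b$ is smooth. So $dF$ is onto at the generic point of
$C$, and $\xi=0$.

Suppose $x$ vanishes identically there. Then $u_1,u_2$ generate $f^*\sO(1)$ on $C$,
so $\deg f^*H|_C\ge0$. By \eqref{pos},
$$
\deg f^*N_j|_C\ \ge\ a_jk/m\ >\ 2g-2\,,
$$
and again $\xi=0$.
\end{proof}

So we have an equivariant virtual class $[\sQ_\delta]^\vir$. The two-term complex
in \eqref{obs} has rank $3$. Because $\sum a_j=m$, its degree on $C'$ is $2\delta$.
The virtual dimension is therefore
\begin{equation}\label{vdim}
\dim T+1+3(1-g)+2\delta\,.
\end{equation}

The determinant of $Rc_*f^*\sO(1)$ is an equivariant line bundle on
$\sQ_\delta\times_T\sC$. Define
$$
\widehat h_i=p_i^*\Big(c_1\big(\det Rc_*f^*\sO(1)\big)+v\Big)\,,\qquad
\Omega_\delta=\rho_*\Big(\prod_{i=1}^n\widehat h_i\cap[\sQ_\delta]^\vir\Big)\,.
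$$
The class $\Omega_\delta$ lies in $\CH^*(T)[t_1,t_2]$. By \eqref{vdim} it is
homogeneous of degree $3g-4+n-2\delta$. Hence
\begin{equation}\label{vanish}
\Omega_\delta=0\qquad\text{for }\delta\gg0\,.
\end{equation}
This is the source of all our rational equivalences.

We now compute the series
$$
\Omega=\sum_\delta(t_1t_2y)^\delta\,\Omega_\delta
$$
by virtual localization \cite{GP1}, \cite{CKL}. A fixed map sends the main
component to the base or to one of the vertices. Accordingly
\begin{equation}\label{split}
\Omega=\Omega^{\mathrm{base}}+\Omega^{\mathrm{vert}}\,,
\end{equation}
both terms having coefficients in $\CH^*(T)\otimes\Q(t_1,t_2)$.

The fixed loci have the following standard description. A \emph{tail} is a
$\TT$-fixed stable map of genus $0$ with one marked point, to a fibre over
$\sC\times B$, such that the component carrying the marked point is not mapped into
the fixed locus. The tangent line at the marked point has a nonzero weight.

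If the main component goes to the base, then $b\in B^\circ$ by Lemma
\ref{lem:nosec}. So in every case the fixed component of $\sY$ which contains the
main component has no rational curves in the relevant fibre. A fixed map therefore
consists of
\begin{enumerate}
\item[(i)] a section $\varphi$ over $C$ of $\sX$, $\infty_1$ or $\infty_2$;
\item[(ii)] a point $(q_1,\dots,q_r)$ of the Fulton--MacPherson space $\sC[r]$ of $r$
points on the fibres of $\sC\to T$, whose bubbles are contracted by $f$;
\item[(iii)] $r$ tails, of some degrees $e_1,\dots,e_r>0$, attached at the $q_j$.
\end{enumerate}
The points $p_i$ play no part in the definition of $\sC[r]$. We write $h(p_i)$ and
$h(q_j)$ for the pullbacks of $\varphi^*h$ along these points, and $[q_j=p_i]$ for the
divisor where $q_j$ lies over $p_i$.

\begin{lem}\label{lem:hhat}
On such a fixed locus,
$$
\widehat h_i=h(p_i)+\sum_{j=1}^re_j\,[q_j=p_i]\,.
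$$
\end{lem}

\begin{proof}
Restricting to the complement of the tails gives a surjection from
$Rc_*f^*\sO(1)$ onto $\varphi^*\sO(1)$. The kernel is a sum of $r$ terms. The $j$-th
consists of the sections on the $j$-th tail which vanish at the node, and is a vector
bundle of rank $e_j$ on the graph of $q_j$. The determinant of a bundle of rank $e$ on
a Cartier divisor $\Gamma$ is $\sO(e\Gamma)$, whatever its weights may be.
\end{proof}

\section{Contribution of the vertices}\label{sec:vert}

We need no formula for $\Omega^{\mathrm{vert}}$, only the following.

\begin{prop}\label{prop:vert}
Every coefficient of $\Omega^{\mathrm{vert}}$ is a $\Q(t_1,t_2)$-linear combination of
tautological classes pulled back from $\sM_{g,n}$.
\end{prop}

\begin{proof}
Let $\sQ_\delta(\sP)$ be the space defined like $\sQ_\delta$ but with target $\sP$. On
the open part where $H^1(C',f^*N)=0$, the spaces $H^0(C',f^*N)$ form a vector bundle
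$\sN$. There $\sQ_\delta$ is the zero locus of the section of $\sN$ given by the
$F_j$, and \eqref{obs} is the induced obstruction theory.

By the last case in the proof of Lemma \ref{lem:perfect}, this open part contains all
fixed loci of $\sQ_\delta(\sP)$ with main component at a vertex. Hence
$\Omega^{\mathrm{vert}}$ is the contribution of these loci to the localization formula
for
$$
\rho_*\Big(\eu(\sN)\prod_i\widehat h_i\cap[\sQ_\delta(\sP)]^\vir\Big)\,,
$$
where $\eu$ denotes the equivariant Euler class. The equations $F_j$ no longer appear.

These loci are described by (i)--(iii), with tails in $\sP$. The tails of a given
degree at $\infty_a$ form a fibre bundle over $\sC\times B$ associated with $W$. The
classes to be integrated over its fibres are built from $W$ and the $N_j$. So the
integral is a universal expression in the Chern classes of $W$ and $N_j|_{\infty_a}$
and in the cotangent class at the node. By \eqref{cW}, these Chern classes are
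polynomials in $c_1(\omega_{\sC/T})$, $\beta$, $t_1$, $t_2$.

The main component contributes the Euler classes of the derived direct images on
$T\times B$ of $T_{\sP/\sC\times B}|_{\infty_a}$ and $N|_{\infty_a}$. By \eqref{cW} and
the Grothendieck--Riemann--Roch theorem these are polynomials in $\beta$ and the
$\kappa_j$. The insertions are given by Lemma \ref{lem:hhat}, with $h=v-t_a$.

We are left with push-forwards from $\sC[r]\times B$ to $T$ of monomials in $\beta$,
tautological classes, cotangent classes at the $q_j$, the values of
$c_1(\omega_{\sC/T})$ at the $q_j$, and the divisors $[q_j=p_i]$. Such a push-forward is
tautological, as one sees by forgetting the $q_j$ one at a time.
\end{proof}

\section{Contribution of the base}\label{sec:base}

Let $\sS_d$ be the stack over $T\times B^\circ$ of sections $\varphi:C\to\sX$ for which
the induced map $f:C\to E_b$ has degree $d$. By section \ref{sec:pencils} it is obtained
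from the $\ell$-primitive part of $\sH_d\times_{\sM_{1,1}}B^\circ$ by the base change
$T\to T_0$. Its dimension $2g-1+n$ equals its virtual dimension $\dim T+1+(1-g)$. So its
virtual class is its fundamental class. Since the preimage of $o$ is cut out by a
semi-invariant form of degree $\nu$, we have
\begin{equation}\label{ho}
\nu\,\varphi^*h=f^*[o]\,.
\end{equation}
In particular $\varphi^*h$ has degree $d/\nu$, and $\varphi^*H$ has degree
$\delta_0=d/\nu-k/m$.

\begin{prop}\label{prop:base}
The component of $\Omega^{\mathrm{base}}$ in $\CH^{g+n-2}(T)$ is
$$
(t_1t_2)^{g-1}\,y^{-k/m}\,I_0^{2-2g}\sum_{d\ge1}q^d\,
\rho_*\bigg(\prod_{i=1}^n\Big((1+DL)\,h(p_i)-\frac{DI_0}{I_0}\,\psi_i\Big)\cap[\sS_d]\bigg)\,,
$$
where $q$ is given by \eqref{mirror}.
\end{prop}

We first sum the tails. Everything now takes place over $B^\circ$, where $\beta=0$ and
$\sX$ is smooth. The normal bundle $N_\sX$ of $\sX$ in $\sY$ has Chern roots $H+t_1$ and
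$H+t_2$. Let $F$ run over the components of the space of tails with marked point on
$\sX$. Write $e$ for the degree of $F$, and $\alpha$ for the equivariant Chern class of
the tangent line at the marked point. Put
$$
\varepsilon(z)=\eu(N_\sX)\sum_F(t_1t_2y)^e\,
\ev_*\bigg(\frac{[F]^\vir}{\eu(N_F^\vir)\,(\alpha-z)}\bigg)\,.
$$
We expand this as a power series in $z$ and $y$ with coefficients in
$\CH^*(\sX|_{B^\circ})\otimes\Q(t_1,t_2)$. By the \emph{order} of a term we mean its
codimension plus its degree in $z$; the $t_a$ are treated as scalars.

\begin{lem}\label{lem:tails}
$\varepsilon(z)=(1-I_0)\,z+I_1\,h+{}$terms of order at least $2$.
\end{lem}

\begin{proof}[Proof of lemma]
Let $\sK_e$ be the space of all one-pointed stable maps of genus $0$ and degree $e$ to the
fibres of $\sY\to\sC\times B^\circ$. Givental's mirror theorem gives
\begin{equation}\label{giv}
[\sY]+\sum_{e>0}(t_1t_2y)^e\,\ev_*\frac{[\sK_e]^\vir}{z(z-\psi)}=\sI\cap[\sY]\,,
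\end{equation}
where
$$
\sI=\sum_{e\ge0}(t_1t_2y)^e\,
\frac{\prod_j\prod_{s=1}^{a_je}(a_jh+sz)}
{\prod_{s=1}^e(h+sz)^m(H+t_1+sz)(H+t_2+sz)}\,.
$$
Indeed, $\sK_e$ is cut out in the corresponding space for $\sP$ by first requiring the
marked point to lie on $\sY$, and then by a section of the bundle $\sN'$ of sections of
$f^*N$ vanishing at the marked point. So the $e$-th term on the left is the restriction to
$\sY$ of the class $\ev_*\big(\eu(\sN')/z(z-\psi)\big)$ on $\sP$. This class is computed in
\cite[\S9]{Gi} for the bundle $\bigoplus\sO(a_j)$ on $\PP^{m+1}$. There is no change of
variables, because $\sum a_j<m+1$. The computation is equivariant for the maximal torus of
$\mathrm{GL}_{m+2}$ and for the scalings of the $\sO(a_j)$, so it holds in any projective
bundle.

Now apply localization to \eqref{giv}, take the component along $\sX$, and multiply by
$\eu(N_\sX)$. A fixed point of $\sK_e$ with marked point on $\sX$ is either a tail, for which
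$\psi=-\alpha$, or a contracted component with $r\ge2$ tails attached. Hence
$$
z\,\sI|_\sX=z+\varepsilon(-z)+\sum_{r\ge2}\frac1{r!}\int_{\overline{\sM}_{0,r+1}}
\frac{\varepsilon(\psi_1)\cdots\varepsilon(\psi_r)}{z-\psi_0}\,.
$$
The last sum involves only negative powers of $z$. So $z+\varepsilon(-z)$ is the regular
part of the Laurent expansion of $z\,\sI|_\sX$ at $z=0$.

The factor $t_1t_2/(H+t_1+sz)(H+t_2+sz)$ is $1$ plus terms of positive order. Therefore
$\sI|_\sX$ equals the series \eqref{I01}, which has order $0$, plus terms of positive order.
We get $z+\varepsilon(-z)=I_0z+I_1h$ up to terms of order at least $2$.
\end{proof}

\begin{proof}[Proof of proposition]
Write $\psi(q_j)$ for the cotangent class at $q_j$ on $\sC[r]$, and $\varepsilon_j$ for the
pullback of $\varepsilon(\psi(q_j))$ along $\varphi(q_j)$. Let $D_j$ be the operator $D$ acting
on the factor $\varepsilon_j$ alone; it multiplies by the degree $e_j$ of the $j$-th tail. By
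Lemma \ref{lem:hhat}, the localization formula reads
\begin{multline}\label{loc}
\Omega^{\mathrm{base}}=\sum_{d,r}\frac{(t_1t_2y)^{\delta_0}}{r!}\,
\rho_*\bigg(\frac{[\sS_d\times_T\sC[r]]}{\eu\big(R\Gamma(C,\varphi^*N_\sX)\big)}\\
\times\prod_{i=1}^n\Big(h(p_i)+\sum_{j=1}^r[q_j=p_i]D_j\Big)\prod_{j=1}^r\varepsilon_j\bigg)\,.
\end{multline}
The Euler class in the denominator is $(t_1t_2)^{\delta_0+1-g}$ plus terms of positive
codimension.

The space $\sS_d\times_T\sC[r]$ has dimension $2g-1+n+r$, and each of the $n+r$ factors in the
second line of \eqref{loc} raises codimension by at least $1$. So every term of \eqref{loc} has
dimension at most $2g-1$, that is, codimension at least $g+n-2$ in $T$. To get the component of
codimension exactly $g+n-2$, we replace the Euler class by its constant term and, by Lemma
\ref{lem:tails}, replace $\varepsilon_j$ by
$$
(1-I_0)\,\psi(q_j)+I_1\,h(q_j)\,.
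$$

Expand the product over $i$. Let $K\subset[n]$ be the set of indices for which a term
$[q_j=p_i]D_j$ is chosen. Since the $p_i$ are disjoint, different $i\in K$ require different
$j$. The locus where these $q_j$ lie over the corresponding $p_i$ is obtained from the pointed
curve $(C,(p_i)_{i\in K})$ by adding $r'=r-|K|$ further points, that is, by taking the universal
curve $r'$ times. Write $\widetilde\psi_i$ for the cotangent class at the point lying over $p_i$,
and let $\pi$ be the projection to $\sS_d$. The choice of the indices $j$ turns $1/r!$ into
$1/r'!$. So we must compute
\begin{multline}\label{clust}
\sum_{r'\ge0}\frac1{r'!}\,\pi_*\bigg(\prod_{i\in K}\big(-DI_0\,\widetilde\psi_i+DI_1\,h(p_i)\big)\\
\times\prod_{j=1}^{r'}\big((1-I_0)\,\psi(q_j)+I_1\,h(q_j)\big)\bigg)\,.
\end{multline}

Consider the terms in which exactly $s$ of the added points carry $h$. We remove the others by
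the dilaton equation. Summing over their number produces the factor
$$
\big(1-(1-I_0)\big)^{-(2g-2+|K|+s)}=I_0^{-(2g-2+|K|+s)}\,.
$$
Each of the $s$ remaining points now carries $L\,h(q_j)$. By the divisor equation, forgetting
such a point acts on polynomials in the $\widetilde\psi_i$ as the operator
$$
L\Big(\frac d\nu+\sum_{i\in K}h(p_i)\frac{\partial}{\partial\widetilde\psi_i}\Big)\,.
$$
The sum over $s$ exponentiates this operator. It multiplies by $e^{Ld/\nu}$ and replaces
$\widetilde\psi_i$ by $\psi_i+L\,h(p_i)$. Since $(DI_1-L\,DI_0)/I_0=DL$, the sum \eqref{clust}
equals
$$
I_0^{2-2g}\,e^{Ld/\nu}\prod_{i\in K}\Big(DL\cdot h(p_i)-\frac{DI_0}{I_0}\,\psi_i\Big)\,.
$$
Multiply by $\prod_{i\notin K}h(p_i)$ and sum over $K$. The proposition follows, since
$y^{\delta_0}e^{Ld/\nu}=y^{-k/m}q^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmP}]
By \eqref{vanish}, \eqref{split} and Proposition \ref{prop:vert}, all but finitely many
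coefficients of the series in Proposition \ref{prop:base} are tautological. Remove the factor
$(t_1t_2)^{g-1}y^{-k/m}$, push forward to $\sM_{g,n}$, and divide by the degree of $T$ over its
image in $T_0$. Then sum over the components of $T_0$ and divide by the degree of
$B^\circ\to\sM_{1,1}$. Using \eqref{ho}, we find that the power series in $w$
\begin{equation}\label{Pi}
\Pi:=I_0^{2-2g}\sum_{J\subset[n]}(1+DL)^{|J|}\Big(-\nu\,\frac{DI_0}{I_0}\Big)^{n-|J|}
\psi_{J^c}\,S^J_\ell
\end{equation}
has all but finitely many of its coefficients tautological. It has no constant term.

These coefficients have codimension $g+n-2$. If $n\ge2$, tautological classes of this
codimension are zero. If $n=1$, each coefficient is the pullback of a class
$\xi\in\CH^{g-1}(\sM_g)$. Multiplying by $\psi_1$ and pushing forward to $\sM_g$ gives
$(2g-2)\xi$. So if the coefficient is tautological, then $\xi$ is tautological, and hence zero.
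In either case $\Pi$ is a polynomial.

By \eqref{mirror} we have $\theta=\nu(1+DL)^{-1}D$. Dividing \eqref{Pi} by
$I_0^{2-2g}(1+DL)^n$ and using \eqref{wronsk} gives \eqref{basic}.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{thmB}}\label{sec:concl}

For $J\subset[n]$ let $\Phi^J_\ell$ denote the left side of \eqref{basic} for the set of marked
points $J$, pulled back to $\sM_{g,n}$. Thus $\Phi_\ell^\emptyset=0$. Let $\widehat S^J_\ell$ be
defined in the same way with $E_2/12$ in place of $\theta\log I_0$. By the binomial theorem,
\begin{align}
\widehat S^J_\ell&=\sum_{K\subset J}\Big(\theta\log I_0-\frac{E_2}{12}\Big)^{|J|-|K|}
\psi_{J\setminus K}\,\Phi^K_\ell\,,\label{inv1}\\
S^J_\ell&=\sum_{K\subset J}\Big(\frac{E_2}{12}\Big)^{|J|-|K|}
\psi_{J\setminus K}\,\widehat S^K_\ell\,.\label{inv2}
\end{align}
Theorem \ref{thmP} and Lemma \ref{lem:isog} now show that the coefficients of all these series,
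and of the $S^J$, span a subspace of finite dimension in the Chow ring. Convergence and modularity
are understood with values in this subspace.

By property (a) of section \ref{sec:pencils}, $\theta\log I_0-E_2/12$ is a meromorphic modular form
of weight $2$ for $\Gamma_0(\ell^2)$. It is holomorphic at the cusps, and in the upper half-plane it
has poles only at the zeros of $I_0$. So by Theorem \ref{thmP} and \eqref{inv1}, each
$\widehat S^J_\ell$ is a meromorphic modular form of weight $2g+2|J|-2$ for $\Gamma_0(\ell^2)$. By
(b), $\widehat S^J_2$ is holomorphic in the upper half-plane. By (c), $\widehat S^J_3$ vanishes at
every cusp.

We next remove the poles. The operators $P^{(r)}_\ell$ and their inverses, acting on series without
constant term, preserve convergence in the disc $|q|<1$. They also preserve polynomial growth of
the coefficients. The series $S^J_2$ converge in the disc by \eqref{inv2}. By Lemma \ref{lem:isog}, so
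do $S^J$ and $S^J_3$, and hence $\widehat S^J_3$. Thus $\widehat S^J_3$ is a cusp form.

In particular its coefficients grow polynomially. Going back through \eqref{inv2} and Lemma
\ref{lem:isog}, the same holds for $S^J_3$, $S^J$, $S^J_2$ and $\widehat S^J_2$. Therefore
$\widehat S^J_2$ is holomorphic at all cusps \cite[Proposition 1.2.4]{DS}.

Put $k=2g+2|J|-2$. By \eqref{inv2} we have shown that
$$
P^{(|J|)}_2S^J\in\QM_k(4)\,,\qquad P^{(|J|)}_3S^J\in\QS_k(9)\,.
$$
Lemma \ref{lem:two} gives $S^J\in\QS_k(1)$.

It remains to determine the dependence on $E_2$. Differentiating \eqref{inv2}, we get
$$
\frac{\partial}{\partial E_2}S^J_2=\frac1{12}\sum_{i\in J}\psi_i\,S_2^{J\setminus\{i\}}\,.
$$
By \eqref{dV} and \eqref{defP}, $\partial/\partial E_2\circ P_2^{(r)}=P_2^{(r-1)}\circ\partial/\partial E_2$.
So $P_2^{(|J|-1)}$ kills the series
$$
\frac{\partial}{\partial E_2}S^J-\frac1{12}\sum_{i\in J}\psi_i\,S^{J\setminus\{i\}}\,.
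$$
This series has no constant term, because $S^J\in\QS_k(1)$. It is therefore zero. This proves
\eqref{anomaly}, for every subset $J$.

It follows from \eqref{Shat} that $\partial\widehat S/\partial E_2=0$. So $\widehat S$ is a modular form
of weight $2g+2n-2$ for $\mathrm{SL}_2(\Z)$. A curve of genus $g\ge2$ has no map of degree $1$ to an
elliptic curve. Hence $\widehat S=O(q^2)$, and $\widehat S$ is divisible by $\Delta^2$. Theorem
\ref{thmB} is proved.

For $n=1$ the series $\widehat S$ is the pullback of $\sum Z_dq^d$, and the pullback from $\sM_g$ to
$\sM_{g,1}$ is injective on Chow groups. This gives Theorem \ref{thmA}. Corollary \ref{corC} follows from
Lemma \ref{lem:ram}.\qed

\section{Examples}\label{sec:ex}

Theorem \ref{thmA} can be put in the form familiar from \cite{Bor}. Let $\sum c_jq^j$ be a modular form of
weight $2-2g$ with rational coefficients and a pole only at the cusp. Its product with $\sum Z_dq^d$ has
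weight $2$, so has no constant term. Thus
$$
\sum_{d>0}c_{-d}\,Z_d=0\quad\text{in }\CH^{g-1}(\sM_g)\,.
$$

\begin{exam}
For $g\le11$ and $g=13$ we have $\Mod_{2g-24}=0$, so $Z_d=0$ for all $d$. In cohomology this is in
\cite{GGI}. In the Chow ring it was known for $g\le9$, where all classes are tautological, and for $d=2$,
$g=10,11$, by the work of Canning and Larson \cite{CL1}, \cite{CL2}. More generally, Theorem \ref{thmB} gives
$S^{[n]}=0$ whenever $g+n\le12$.
\end{exam}

\begin{exam}
For $g=12,14,15,16,17,19$ the space $\Mod_{2g-24}$ is a line, so every $d$-elliptic cycle is rationally
equivalent to an explicit multiple of the bielliptic one. In genus $12$,
$$
\sum_dZ_d\,q^d=Z_2\cdot\Delta^2=Z_2\,(q^2-48q^3+1080q^4-15040q^5+\dots)\,.
$$
Since $Z_2$ is nonzero in cohomology \cite{vZ}, this determines all linear relations among the $Z_d$ in
$\CH^{11}(\sM_{12})$. In genus $14$ one finds $Z_3=192\,Z_2$ and $Z_4=-8280\,Z_2$.
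\end{exam}

\begin{exam}
Take $g=12$ and $n=2$. Then $\widehat S=0$, because $\Mod_2=0$. Using $\theta\Delta^2=2E_2\Delta^2$, we obtain
$$
S^{\{1,2\}}_d=\frac d{24}\,(\psi_1+\psi_2)\,Z_d\quad\text{in }\CH^{12}(\sM_{12,2})\,.
$$
\end{exam}

\begin{remark}\label{rem:boundary}
Smoothness of $C$ is essential in Lemmas \ref{lem:nosec} and \ref{lem:perfect}. On a reducible curve the torsor
may be trivial over a subcurve of positive genus. That subcurve can then be contracted to a node of a singular
$X_b$, and the complex \eqref{obs} acquires cohomology in degree $2$. An extension of the argument to
$\overline{\sM}_g$ would have to treat these maps.
\end{remark}

\end{document}
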